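# Cubulating small cancellation free products up to the sharp constant 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martin and Steenbock proved that a $C'(1/6)$ quotient of a free product of cubulable groups is cubulable. Beyond $1/6$, a non-metric condition $C(p)$ has to be added. With such a condition we raise the constant to any $\lambda<4/17$, and to any $\lambda<1/4$ if the relator lengths occupy boundedly many scales. The constant $1/4$ is sharp: for every $\lambda>1/4$ and every $p$ there is an infinite $C'(\lambda)$–$C(p)$ group with property (T) whose relators all have the same length. In particular, no condition $C(p)$ implies cubulability.

## 1. Introduction

A group is *cubulable* if it acts properly and cocompactly on a CAT(0) cube complex.

Let $F$ be the free product of finitely many groups $A_i$. It acts on the Bass–Serre tree $T$ of the star with leaves $A_i$ and trivial central group. Let $\mathcal R\subset F$ be a finite set of hyperbolic elements, and let $\mathcal R^*$ consist of their conjugates and the inverses of these. Write $|r|$ for translation length.

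A *piece* of $r\in\mathcal R^*$ is a segment common to the axes of $r$ and of some $r'\in\mathcal R^*\setminus\{r^{\pm1}\}$. We use the geometric forms of the classical conditions [LS, V.9]:

- $C'(\lambda)$: every piece of every $r$ is shorter than $\lambda|r|$.
- $C(p)$: no segment of length $|r|$ in the axis of $r$ is a concatenation of fewer than $p$ pieces of $r$.

We say that there are *at most $k$ scales* if the relator lengths lie in $k$ intervals of the form $[a,2a]$.

### Previous results

Wise cubulated finitely presented $C'(1/6)$ groups [Wi]. His walls exist whenever three consecutive pieces cover at most half of a relator. Martin and Steenbock [MS] proved that $F/\langle\!\langle\mathcal R\rangle\!\rangle$ is cubulable if the $A_i$ are cubulable and $\mathcal R$ satisfies $C'(1/6)$.

Jankiewicz and Wise gave another proof for $C'(1/20)$ [JW]. Einstein and Ng proved a relatively geometric version for $C'(1/6)$ [EN]. Random quotients at density below $1/6$ are cubulated in [EKMNS]. To my knowledge, $1/6$ has remained the best constant for general presentations, even over free groups and even assuming $C(p)$ for large $p$.

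In the other direction, Munro and Petyt found a non-hyperbolic $C(6)$ group that is not cubulable [MuP]. They record as open whether there is a $p$ such that all $C(p)$ groups are cubulable.

The condition $C'(1/6)$ implies $C(7)$, and its constant cannot be increased without a further hypothesis. Indeed, $(\mathbb Z/3*\mathbb Z/3)/\langle\!\langle(ab)^3\rangle\!\rangle$ satisfies $C'(\lambda)$ for all $\lambda>1/6$, and this Euclidean triangle group is not cubulable [Ha]. We therefore impose the metric and non-metric conditions separately.

### New results

**Theorem A.** *There are constants $p(\lambda)$ and $p(\lambda,k)$ with the following property. If the $A_i$ are cubulable, then $F/\langle\!\langle\mathcal R\rangle\!\rangle$ is cubulable whenever $\mathcal R$ satisfies one of:*

- *(a) $C'(1/5)$ and $C(163)$;*
- *(b) $C'(\lambda)$ and $C(p(\lambda))$, where $\lambda<4/17$;*
- *(c) $C'(\lambda)$ and $C(p(\lambda,k))$, where $\lambda<1/4$ and there are at most $k$ scales.*

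Relators may be proper powers, and nothing else is assumed about the factors. Theorem A follows from a statement about complexes.

**Theorem B.** *Let $X$ be a simply connected polygonal complex satisfying (a), (b) or (c). If $G$ acts cocompactly on $X$ with trivial edge stabilisers and cubulable vertex stabilisers, then $G$ is cubulable.*

This applies to Cayley complexes of ordinary finite presentations. Those groups are hyperbolic, so they are also virtually special, linear and residually finite [Ag].

**Theorem C.** *For every $\lambda>1/4$ and every $p$, some infinite hyperbolic group with property (T) has a finite $C'(\lambda)$–$C(p)$ presentation with relators of equal length. The conditions hold both in the classical sense and over the free product of the cyclic groups on the generators.*

Infinite groups with property (T) are not cubulable [NR]. So the constant in (c) is sharp already for $k=1$, and the question in [MuP] has a negative answer. I do not settle the endpoint $\lambda=1/4$, the best values of $p$, or whether the bound on scales is needed.

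### Method and credits

Beyond $1/6$, Wise's antipodal walls can run around a cell and cross themselves. We let walls cross cells at random, and show that they then tend to leave such runs (§3). A Riesz product removes all long runs while preserving the equations needed to glue a periodic wall (§4). Sparse surgery then lets us prescribe a wall at any one place (§5).

The blow-up, the notion of far apart points, and the Helly argument for cocompactness are adapted from [MS] and [Wi]. Non-antipodal walls appear in [MP]. Solving gluing equations with an invariant measure is an idea from [Ag].

Theorem C uses harmonic cocycles in the spirit of [Gr], the small-bias sets of [AGHP], and the expander pairing of [RV]. The density threshold for property (T) in random groups is also $1/4$ [As, Op], but above that density random presentations fail even $C(6)$.

## 2. Small cancellation complexes

A *polygonal complex* is a combinatorial 2-complex whose 2-cells, called *cells*, are attached along distinct immersed cycles. Write $n_R$ for the perimeter of a cell $R$. A *piece* is a path that runs along cell boundaries in two essentially different ways. The conditions $C'(\lambda)$ and $C(p)$, and scales, are defined using perimeters.

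We use two standard facts about simply connected $C(6)$ complexes ([MW, Theorem 9.4], [OP, §6]).

**(S1)** A reduced disc diagram other than a point is a single cell, or has a spur, or has two shells. A *spur* is an edge ending at a vertex of valence one. A *shell* is a cell whose boundary consists of a subpath of the boundary of the diagram, called its *outer path*, and at most three pieces.

**(S2)** Cells are embedded. Two distinct cells are disjoint, or meet in a single vertex or a single piece.

### Theorem B implies Theorem A

We first recall why the factors embed in $G=F/\langle\!\langle\mathcal R\rangle\!\rangle$. Attach a presentation complex $P_i$ of $A_i$ to the $i$-th leaf of the star. Then attach relator cells along cyclic normal forms.

Suppose that an essential loop of some $P_i$ bounds a disc diagram, and choose one with fewest relator cells. Form the planar graph with a vertex for each relator cell and an edge dual to each star edge. Pass to an innermost component. If it has a loop, pass further to an innermost loop together with what it encloses.

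Around each bounded face the syllables multiply to $1$ in a vertex group. So there are no monogons, and a family of edges separated by bigons represents a common segment of two axes. Except possibly for the loop, this segment is a piece, since otherwise two distinct relator cells cancel.

Merge these families. The resulting graph has $V$ vertices and $E\ge1$ edges. Its bounded faces have at least three sides, so $E\le3V-4$. All but at most one of its vertices have degree at least six, so $E\ge3V-3$. This is a contradiction.

Thus $\langle\!\langle\mathcal R\rangle\!\rangle$ acts freely on $T$. Attach to the quotient graph one cell along each distinct cycle $\mathrm{axis}(r)/\langle r\rangle$. The result is simply connected, and its pieces lift to pieces in $T$. It satisfies the hypotheses of Theorem B.

### Conventions

Until §7, $X$ and $G$ are as in Theorem B. In case (a) put $\lambda=1/5$. Otherwise increase $\lambda$ slightly so that it is rational. Put $\varepsilon=1-4\lambda$.

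Subdivide all edges equally, so that every $n_R$ is even, $\lambda n_R$ is an integer greater than $1$, and $\varepsilon n_R\ge2$. By cutting each edge into at least $p$ parts, we may also declare single edges to be pieces without losing $C(p)$. Each edge lies in finitely many cells, because $G$ acts cocompactly and freely on edges.

The *piece length* $\|Q\|$ of a path $Q$ is the least number of pieces whose concatenation is $Q$. An embedded path is *taut* if $\|Q\|\le\|Q'\|+2$ whenever $Q$ is a subpath and $Q'$ is a path with the same endpoints as $Q$. Any two vertices are joined by a taut path: take a shortest path among those of least piece length.

Lemma 3.1 provides a constant $M$ independent of $p$, equal to $1$ in case (a). We set
$$K=\max(5,M+1),\qquad L=10K+4,\qquad p=3L+1.$$
In case (a) this gives $p=163$.

### Convexity

Let $Y$ be connected, and let $Y\to X$ be a combinatorial map that is an immersion on 1-skeleta. Call it *$L$-convex* if the following holds. Whenever a path $Q$ in $Y$ maps to a subpath of the boundary of a cell $C$ and $\|Q\|>L$, the path $Q$ lies in a cell of $Y$ mapping to $C$. For example, a single cell is $L$-convex.

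**Lemma 2.1.** *An $L$-convex map is an embedding on 1-skeleta. Its image contains every taut path between two of its vertices.*

*Proof.* We show that a taut path $\gamma$, possibly trivial, between the images of vertices $y,y'$ lifts to a path from $y$ to $y'$. Suppose not. Choose a counterexample, a path $\sigma$ in $Y$ from $y$ to $y'$, and a diagram for $\sigma\gamma^{-1}$, minimising first area and then perimeter.

The diagram is reduced and is not a point. It has no spur: one inside $\sigma$ could be deleted, and one at a corner could be removed by moving $y$ or $y'$, or both if $\gamma$ is trivial.

By (S1), some cell is bounded by a subpath $Q$ of $\sigma$, a subpath $Q'$ of $\gamma$, and at most three pieces. Indeed, take the only cell, or a shell with at most one corner interior to its outer path.

If $\|Q\|>L$, we can push $\sigma$ across this cell and reduce the area. Otherwise tautness gives $\|Q'\|\le L+5$. Then the boundary of the cell has piece length at most $2L+8<p$, a contradiction. ∎

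**Lemma 2.2.** *Finitely many pairwise intersecting $L$-convex subcomplexes have nonempty connected intersection.*

*Proof.* A nonempty intersection is connected by Lemma 2.1, hence $L$-convex. By induction it suffices to treat three subcomplexes.

Choose a triangle with one side in each, and a diagram filling it, minimising first area and then perimeter. If there is no common vertex, all sides are nontrivial. As before there are no spurs, and no cell meets a side in a subpath of piece length greater than $L$.

If the diagram is a single cell, then $p\le3L$. Otherwise some shell has at most one corner interior to its outer path, and $p\le2L+3$. Both are impossible. ∎

## 3. Random chords and runs

A *chord* of a cell $R$ is a pair of points of $\partial R$, each a vertex or an edge midpoint, that lie on no common path in $\partial R$ of piece length at most $2$. Define
$$D_R=\begin{cases}\{2n_R/5,\ 3n_R/5\}&\text{in case (a)},\\ \mathbb Z\cap[2\lambda n_R,(1-2\lambda)n_R]&\text{in cases (b), (c)}.\end{cases}$$
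This set is invariant under $t\mapsto n_R-t$. Two midpoints joined by an arc of $\partial R$ with length in $D_R$ form a chord, which we call *standard*.

A *leg* at a midpoint $x$ consists of a cell $C$, its *core*, and an embedded path from $x$ to a vertex of $C$, its *foot*, meeting $C$ only at the foot. Its length is a half-integer.

Orient $\partial C$. A cell $R\neq C$ is a *forward cell* of a leg of length $a$ if $\partial R$ contains the leg followed by the arc $R\cap C$, traversed positively, and
$$a<\lambda n_R<a+s,\qquad\text{where } s=|R\cap C|.$$
There is at most one forward cell. Given two, the one with smaller $s$ would contain a piece violating $C'(\lambda)$. The *backward cell* is defined with the opposite orientation. If both exist, they are distinct and part at the foot.

Let $R$ be the forward cell and let $t\in D_R$. Travel distance $t$ from $x$ around $R$, starting along the leg, to reach a midpoint $x'$. The part of this arc beyond $R\cap C$ is a leg at $x'$ of length
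$$a'=t-a-s>0.$$
Note that $a'+s>\lambda n_R$. So if $a'<\lambda n_R$, then $R$ is the backward cell of the new leg. In this case we call the chord $\{x,x'\}$ a *step along $C$*.

The notion is symmetric. A standard chord is a step along $C$ exactly when one of its two arcs consists of $R\cap C$ and two legs shorter than $\lambda n_R$.

A *run* is a sequence of steps in one direction along one core, each starting at the leg where the previous one ends. Its *trace* is the concatenation of the pieces $R\cap C$.

The *random run* from a leg chooses $t$ uniformly in $D_R$ at each stage. It stops when there is no forward cell or the chosen chord is not a step.

**Lemma 3.1.** *There is $M$, depending only on $\lambda$ and, in case (c), on $k$, such that the random run from any leg makes at least $M$ steps with probability at most $1/2$. In case (a), $M=1$.*

*Proof.* In case (a), the choice $t=3n_R/5$ gives $a'>n_R/5$ and stops the run.

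In the other cases fix $0<\theta<\varepsilon/\lambda$. In case (b) take $\theta>1/4$, which is possible exactly because $\lambda<4/17$.

*A bound on sequences of perimeters.* There is $m$ such that no perimeters $n_1,\dots,n_m$, with partial sums $S_i$, satisfy
$$\theta S_{i+1}\le n_i\qquad(1\le i<m).\tag{1}$$
In case (c), (1) allows at most $2/\theta$ of $n_1,\dots,n_{m-1}$ in each scale. In case (b), put $r_i=S_{i-1}/S_i\in[0,1)$. Then (1) says $r_{i+1}(1-r_i)\ge\theta$, so $r_{i+1}-r_i\ge2\sqrt\theta-1>0$. Either way $m$ is bounded.

By the Markov property, it suffices to bound the probability of making $m$ steps uniformly away from $1$. Suppose instead that it is $1-o(1)$ along a sequence of complexes and legs. We derive (1), using only $C'(\lambda)$ and (S2).

*An estimate.* Let $Z$ be a sum of $i$ independent uniform variables on integer intervals of lengths $d_1,\dots,d_i\ge1$. If a subset $E$ has density $\delta$ in the support $J$ of $Z$, then
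$$(\delta/4)^i\le\mathbb P(Z\in E)\le i\delta.\tag{2}$$
For the upper bound, every atom is at most $1/(1+\max d_j)\le i/|J|$. For the lower bound, the law of $Z$ is symmetric and unimodal, so
$$\mathbb P(Z\in E)\ge\mathbb P(Z-\min J<|E|/2).$$
The last event holds if the $j$-th summand is within $\delta d_j/2$ of its minimum for every $j$.

*The run follows fixed cells.* We show by induction on $i\le m$ that there are cells $R_1,\dots,R_i$, of perimeters $n_1,\dots,n_i$, which the run crosses in its first $i$ steps with probability $1-o(1)$. The case $i=1$ is clear.

Assume the claim for some $i<m$, and sample $t_j\in D_{R_j}$ in advance for $j\le i$. On the stated event, the leg after $i$ steps has a fixed foot and runs along $\partial R_i$. Its length is
$$Z_i=\text{constant}+t_i-t_{i-1}+\cdots\pm t_1.$$
The support $J$ of $Z_i$ consists of $\varepsilon S_i+1$ consecutive half-integers, and (2) applies.

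Let $J'\subset J\cap(0,\lambda n_i)$ be the set of lengths from which a further step has probability greater than $1/2$. Then $\mathbb P(Z_i\in J')=1-o(1)$. By (2), $J'$ has density $1-o(1)$ in $J$.

The lengths in $(0,\lambda n_i)$ with a given forward cell $R$ form an interval $I_R$ with at most $\lambda n_R$ elements. These intervals are disjoint and cover $J'$. A nonempty $I_R$ begins at $\lambda n_R-s+\tfrac12$, where $s=|R\cap C|$. From its $j$-th element, at most $j$ of the $\varepsilon n_R+1$ choices of $t$ give a step.

Hence, if $I_R$ begins in $J$, then $J'$ misses a proportion at least $\min(1,\varepsilon/2\lambda)$ of $I_R\cap J$. Together such intervals therefore cover only $o(|J|)$ elements of $J$. At most one other interval meets $J$, so it has density $1-o(1)$. By (2), its cell serves as $R_{i+1}$. This completes the induction.

*Conclusion.* With probability $1-o(1)$ we have
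$$\lambda n_{i+1}-\lambda n_i<Z_{i+1}<\lambda n_{i+1}.$$
The lower bound holds because $t_{i+1}\ge2\lambda n_{i+1}$, $s<\lambda n_{i+1}$ and $Z_i<\lambda n_i$. By (2), $\lambda n_i\ge(1-o(1))\varepsilon S_{i+1}$. This gives (1), a contradiction. ∎

## 4. Periodic walls without long runs

**Proposition 4.1.** *There is a graph $\Sigma_0$ with a free cocompact $G$-action, with vertices labelled equivariantly by midpoints and edges by standard chords joining them, such that:*

1. *a vertex labelled $x$ has exactly one edge in each cell containing $x$;*
2. *every standard chord occurs;*
3. *the trace of every run that labels a path in $\Sigma_0$ has piece length at most $5K$.*

*Proof.* For a midpoint $x$, grow a random tree $\mathcal T_x$ with root labelled $x$. At each vertex, in each cell containing its label other than the cell by which it was reached, choose an independent uniform standard chord from that label.

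Only finitely many legs at $x$ have a forward or backward cell, and we ignore the others. Each leg $\ell$ determines a maximal run $\rho_\ell$ through the root. Its two halves are independent random runs, finite almost surely.

A half *examines* its steps and the chord, if any, that stops it. Its *stem* is its shortest initial part whose trace has piece length at least $3$, or the whole half if there is no such part.

**Step 1. Beyond their stems, the halves are independent.**

Suppose that halves belonging to distinct legs, with cores $C,C'$, examine the same first $j+1$ chords, where $j\ge3$. Let $R_1,\dots,R_{j+1}$ be the cells of these chords. The first step and the core determine the leg, so $C\ne C'$.

For $2\le i\le j$, each of $R_i\cap C$ and $R_i\cap C'$ is one of the two arcs of $\partial R_i$ between $R_{i-1}\cap R_i$ and $R_i\cap R_{i+1}$. They are the same arc, since otherwise four pieces cover $\partial R_i$.

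So the trace of steps $2,\dots,j$ lies in the piece $C\cap C'$. The trace of the first $j$ steps therefore has piece length at most $2$.

It follows that a chord examined by one half after its stem is examined by no other half. Now reveal the chords at the root and all the stems. The unfinished halves continue as independent random runs.

**Step 2. A weight that vanishes on long runs.**

We construct a $G$-invariant rational function $f\ge0$ on unoriented runs that vanishes when the trace has piece length greater than $5K$, and satisfies
$$\mathbb E[f(\rho_\ell)\mid\text{the two stems of }\rho_\ell]=1.\tag{3}$$

Divide $\partial C$ into at least four arcs, called *windows*, each of piece length at least $K$, such that any four consecutive windows together have piece length at most $5K$. Such divisions exist: cut off arcs of piece length $K$ greedily, and add the remainder to the last one.

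Lift windows and traces to the universal cover of $\partial C$. If the trace of $\rho$ does not contain the window $I$, put $f_I(\rho)=1$.

Otherwise let $\ell_I^-$ be the last leg of $\rho$ with foot at or before the start of $I$. Let $\ell_I^+$ be the first leg with foot at or after its end. Let $\chi^\pm$ be the indicator that $\rho$ continues for at least $M$ steps from $\ell_I^\pm$, away from $I$. Let $\alpha^\pm\le1/2$ be the probability that a random run from that leg does so. Put
$$f_I(\rho)=1-\frac{(\chi^--\alpha^-)(\chi^+-\alpha^+)}{(1-\alpha^-)(1-\alpha^+)}.$$
Then $0\le f_I\le2$, and $f_I=0$ when $\chi^-=\chi^+=1$.

Each step contributes one piece to the trace. So if the trace contains consecutive windows $I,I'$, then $\ell_I^+$ and $\ell_{I'}^+$ are at least $K-1\ge M$ steps apart, as are $\ell_I^-$ and $\ell_{I'}^-$. If it contains three consecutive windows, the middle factor therefore vanishes. Thus every product over consecutive windows is at most $4$, and $\prod_If_I$ vanishes when the trace has piece length greater than $5K$.

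To compute the conditional mean, number the windows $I_j$ so that $I_0$ contains the foot of $\ell$. Since $K\ge5$, we may choose the orientation so that the part of $I_0$ ahead of the foot has piece length at least $3$. Consider $\prod_{|j|\le h}f_{I_j}$.

Condition on the backward half, and on the forward half until it stops or reaches the end of $I_h$. This determines the stems and, by the spacing just noted, every factor except $f_{I_h}$. That factor is either already known to be $1$, or depends only on the still undetermined $\chi^+$, which has mean $\alpha^+$. So it has conditional mean $1$ and can be removed.

Remove the factors with $j\ge0$ successively in this way. Then remove those with $j<0$ symmetrically, starting from $-h$. Bounded convergence gives (3) for $\prod_If_I$.

Finally, let $f$ be the average of these products over all permitted divisions of $\partial C$. This makes $f$ invariant under $G$.

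**Step 3. Gluing.**

A *state* $\sigma$ at $x$ records the chords at the root and all the runs $\rho_\ell$. Give it the rational weight
$$\mu(\sigma)=\mathbb P(\sigma)\prod_\ell f(\rho_\ell).$$
Runs with $f>0$ do not go all the way around their cores, so only finitely many states at $x$ have positive weight. By Step 1 and (3), for every set $S$ of legs,
$$\mathbb E\Big[\prod_{\ell\notin S}f(\rho_\ell)\ \Big|\ \text{root chords},\ (\rho_\ell)_{\ell\in S}\Big]=1.\tag{4}$$

The *type* of $\sigma$ in a cell $R\ni x$ consists of its oriented chord $(x,x')$ in $R$, together with those $\rho_\ell$ that leave the root by this chord. The corresponding set of legs depends only on the chord. By (4), the states of a given type $\tau$ have total weight
$$\mathbb P(\tau)\prod_{\rho\in\tau}f(\rho).$$

Reversing the chord and keeping the runs gives a type $\bar\tau$ at $x'$. The chord has probability $1/|D_R|$ from either end. Conditioned on it, $\mathcal T_x$ and $\mathcal T_{x'}$ have the same law up to moving the root. Hence $\tau$ and $\bar\tau$ have equal total weight.

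Multiply all weights by a common denominator. Take $\mu(\sigma)$ black and $\mu(\sigma)$ white vertices for each state $\sigma$. For every type $\tau$, match the black vertices of type $\tau$ bijectively with the white vertices of type $\bar\tau$, and join matched vertices by an edge. This can be done equivariantly because $G$ acts freely on midpoints, and hence on types.

The resulting graph satisfies property 1. Property 2 follows from (4) with $S=\varnothing$.

For property 3, consider a path labelled by a run. The state at its first vertex records a run $\rho$ containing the first step. Since types match, the next vertex records the same run, which therefore contains the second step, and so on. So the given run is part of $\rho$, and $f(\rho)>0$. ∎

## 5. Prescribing a wall at one place

Choose equivariantly, for each vertex $v$ of $X$, a CAT(0) cube complex $Y_v$ on which $G_v$ acts properly and cocompactly. For each edge at $v$, choose equivariantly an *attaching vertex* in $Y_v$. This is possible because edge stabilisers are trivial.

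Let $\widehat X$ be the graph formed from the 1-skeleta of the $Y_v$ by adding the edges of $X$ between their attaching vertices. It is connected and locally finite, and $G$ acts on it properly and cocompactly.

A *site* is one of the following:

- A midpoint $x$ of $X$. Its *position* is $x$, and its *incident cells* are those containing $x$.
- A hyperplane $\mathfrak h$ of some $Y_v$. Its position is $v$. A cell containing $v$ is incident if $\mathfrak h$ separates the attaching vertices of its two edges at $v$.

Each edge of $\widehat X$ is dual to exactly one site. Each cell is incident to finitely many sites. So the stabiliser of a site has finitely many orbits of incident cells.

A *wall system* is a $G$-graph with vertices labelled equivariantly by sites, finitely many by each site. At each vertex there is exactly one edge for each incident cell. That edge is labelled by a chord of the cell joining the positions of its two ends. The components are called *walls*. The graph $\Sigma_0$ is an example.

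Consider a reduced path in a wall, labelled by chords $\{x_{i-1},x_i\}$ of cells $R_i$. Its *doors* are the intersections $R_i\cap R_{i+1}\ni x_i$. The two doors in a cell are disjoint, by the definition of a chord. The *strip* of the path is obtained by gluing copies of the $R_i$ along the doors. Its 1-skeleton immerses in $X$. The system is *straight* if every strip is $L$-convex.

**Proposition 5.1.** *Let $z$ be a site, and let $H$ be a finite index subgroup of its stabiliser that acts freely on the incident cells. Choose $H$-equivariantly, in each incident cell $R$, a chord from the position of $z$ to a midpoint $x_R$. Then some straight wall system has a vertex labelled $z$ whose edges carry these chords.*

*Proof.* A finite graph has finite covers of arbitrarily large girth. Pulling back such a cover of $G\backslash\Sigma_0$, we may assume that $G\backslash\Sigma_0$ has girth greater than $1+\max_Cn_C$.

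*Construction.* Fix an incident cell $R$. There is a closed walk of odd length along standard chords of $R$,
$$x_R=y_0,\ y_1,\ \dots,\ y_{2j+1}=x_R.$$
In case (a), use five moves by $2n_R/5$. Otherwise use $n_R/2$ moves by $n_R/2+1$, followed by one move by $n_R/2$ if $n_R/2$ is even.

Take copies of $\Sigma_0$ numbered $0,\dots,j$. In copy $i$, delete one orbit of edges over the chord $\{y_{2i},y_{2i+1}\}$. For $i<j$, join the free end at $y_{2i+1}$ in copy $i$ equivariantly to the free end at $y_{2i+2}$ in copy $i+1$. Two orbits of free ends remain, both over the orbit of $(x_R,R)$.

Do this for one $R$ in each $H$-orbit of incident cells. Add two copies of $G/H$ as new vertices, with $gH$ labelled $gz$. For each chosen $R$, join one orbit of free ends to each copy of $G/H$, using the prescribed chord. Since $H$ acts freely on incident cells, the result is a wall system.

Along a reduced path, the new edges occur in blocks of one or two. By the girth assumption, consecutive blocks are separated by more than $\max_Cn_C$ edges in a copy of $\Sigma_0$.

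*Straightness.* Let $Q$ be a path in a strip that maps to a subpath of $\partial C$, with $\|Q\|>L$. If one edge of $Q$ lies in a cell of the strip mapping to $C$, then all of $Q$ does, because the strip is immersed. Suppose that no edge does. Shorten $Q$ so that $\|Q\|=L+1$. It is then an embedded arc of $\partial C$.

Let $R_i\cup\dots\cup R_j$ be a minimal substrip containing $Q$. Since $\|Q\|$ is large, $j\ge i+2$. For $i<l<j$, the path $Q$ crosses $R_l$ between $R_{l-1}\setminus R_l$ and $R_{l+1}\setminus R_l$. By (S2), the crossing subpath is all of $s_l=R_l\cap C$.

This piece meets both doors, so by the definition of a chord it contains neither $x_{l-1}$ nor $x_l$. Thus, if the chord in $R_l$ is standard, it is a step along $C$ whose legs lie in the doors. Consecutive such steps form a run.

Now $Q$ consists of $s_{i+1}\cdots s_{j-1}$ and one further piece at each end. There are at most $n_C$ middle chords, so they meet at most one block of new edges. Proposition 4.1 gives
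$$\|Q\|\le1+5K+2+5K+1=L,$$
a contradiction. ∎

## 6. Proof of Theorem B

Apply Proposition 5.1 in the following finitely many ways:

- to one midpoint in each orbit, with every possible choice of chords to midpoints;
- to one hyperplane in each orbit, with any one equivariant choice of chords, where $H$ is the stabiliser of one of its halfspaces.

In the second case, chords exist by $C(p)$. The group $H$ acts freely on incident cells, because an element of $H$ preserving such a cell fixes both of its edges at $v$. Let $\Sigma$ be the disjoint union of the resulting systems.

### The wallspace

Strips embed by Lemma 2.1. So each wall $W$ is a tree, its vertices have distinct positions, and its edges lie in distinct cells.

Let $E(W)$ be the set of edges of $\widehat X$ dual to sites of $W$. Since $X$ is simply connected, the mod $2$ cycles of $\widehat X$ are generated by cycles in the $Y_v$ and by lifts of cell boundaries that are geodesic in each $Y_v$. The former meet $E(W)$ an even number of times. The latter meet it zero or two times.

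Hence $E(W)$ is the coboundary of a partition of the vertices of $\widehat X$. Each edge lies in finitely many sets $E(W)$, so these partitions form a $G$-invariant wallspace.

The group $G$ acts on the dual CAT(0) cube complex. We use the standard criteria ([CN], [MS, §4]). The action is proper if the number of walls separating a vertex $y$ from $gy$ tends to infinity as $g\to\infty$. It is cocompact if there are finitely many orbits of finite families of pairwise crossing walls.

### Properness

Let $y\in Y_u$ and $y'\in Y_{u'}$ be vertices, separated by $w$ walls. Take a taut path $\gamma$ from $u$ to $u'$. Lift it to a path $\widehat\gamma$ from $y$ to $y'$, using a geodesic of length $d_v$ in $Y_v$ for each vertex $v$ of $\gamma$.

By Lemma 2.1, if a wall has two sites positioned on $\gamma$, then the part of $\gamma$ between them lies in the strip joining them.

*Edges of $\gamma$.* Let $x$ be a midpoint on $\gamma$. For each cell $R\ni x$, let $Q_R$ be the maximal subpath of $\gamma$ in $R$ containing $x$. By tautness, the complementary arc of $\partial R$ has piece length at least $p/2-1$. So we can choose a midpoint $x_R$ such that no path in $\partial R$ of piece length at most $2$ contains $x_R$ and meets $Q_R$.

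Some wall has a vertex with the chords $\{x,x_R\}$. Suppose it had another site on $\gamma$, and let $R$ be the first cell of the strip leading there. Then $Q_R$ would reach $x_R$ or the door containing $x_R$, contrary to our choice. So this wall crosses $\widehat\gamma$ only at $x$.

*Edges in $Y_v$.* The number of hyperplanes of $Y_v$ incident to a cell that contains an edge of $\gamma$ at $v$ is bounded by a constant $B_0$. Take any other hyperplane crossing $\widehat\gamma$ in $Y_v$, and a wall containing it.

If this wall had another site on $\gamma$, the first cell of the strip leading there would contain an edge of $\gamma$ at $v$. That is excluded, so this wall also crosses $\widehat\gamma$ exactly once.

Consequently
$$w\ge|\gamma|+\sum_v\max(0,d_v-B_0).$$
Hence $|\widehat\gamma|\le w+B_0(w+1)$. As $G$ acts properly on the locally finite graph $\widehat X$, properness follows.

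### Cocompactness

Let $N(W)\subset X$ be the union of the cells of $W$. If $W$ has no cells, let $N(W)$ be the edge or vertex at the position of its site.

*The subcomplex $N(W)$ is $L$-convex.* Let $Q\subset N(W)\cap\partial C$ be an arc with $\|Q\|=L+1$. Its endpoints lie in one strip. A taut path between them lies both in that strip and in $C$, so it is $Q$ or the complementary arc. Both have piece length greater than $L$, so $C$ belongs to the strip.

For a cell $R$, let $\widehat R\subset\widehat X$ consist of the edges of $R$ and of all geodesics in the $Y_v$ between consecutive attaching vertices. Let $B$ bound the lengths of all these geodesics. Let $\widehat N(W)$ be the union of $E(W)$, the 1-skeleta of the carriers of the hyperplanes of $W$, and the sets $\widehat R$ for the cells of $W$.

This subgraph is connected. Each vertex of $\widehat X$ lies in $\widehat N(W)$ for only finitely many $W$.

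If $W$ and $W'$ cross, then $\widehat N(W)$ meets $\widehat N(W')$. Otherwise each would lie on one side of the other wall. No edge would then leave the intersection of the two opposite sides, so that intersection would be empty.

Let $W_1,\dots,W_m$ cross pairwise. By Lemma 2.2, the $N(W_i)$ share a vertex $v$. Put $Z_i=\widehat N(W_i)\cap Y_v$.

*The $Z_i$ intersect pairwise.* If $\widehat N(W_i)$ and $\widehat N(W_j)$ meet outside $Y_v$, then the connected complex $N(W_i)\cap N(W_j)$ contains an edge at $v$. The attaching vertex of this edge lies in $Z_i\cap Z_j$.

*Each $Z_i$ is close to a convex subcomplex.* If $W_i$ has a hyperplane in $Y_v$, then every cell of $W_i$ containing $v$ is incident to it, because strips embed. In this case let $U_i$ be the carrier of that hyperplane.

Otherwise, any two cells of $W_i$ containing $v$ are consecutive in a strip. Their door contains both $v$ and another point, so they share an edge at $v$. Then $Z_i$ has diameter at most $2B$, and we let $U_i$ be one of its vertices.

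In both cases $U_i$ is convex, its vertices lie in $Z_i$, and $Z_i$ lies within distance $2B$ of $U_i$.

In a CAT(0) cube complex, the union of the cubes meeting a convex subcomplex is convex. Also, finitely many pairwise intersecting convex subcomplexes have a common vertex. Thickening each $U_i$ in this way $2B$ times, we obtain a vertex within distance $2B\dim Y_v$ of every $\widehat N(W_i)$.

Since $\widehat X$ is locally finite and cocompact, there are finitely many orbits of such families. This proves Theorem B, and with it Theorem A. ∎

## 7. Proof of Theorem C

We use the following theorem of Mok, Korevaar–Schoen and Shalom ([Sh]; see [Kl, Appendix A]). If a group with a finite symmetric generating set $S$ does not have property (T), then it has an orthogonal representation $\pi$ and a cocycle $b$, so that $b(gg')=b(g)+\pi(g)b(g')$, with
$$\mathbb E_{s\in S}\,b(s)=0,\qquad\mathbb E_{s\in S}\|b(s)\|^2=1.\tag{5}$$

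Fix $\lambda>1/4$ and $p\ge7$. Put
$$c=4p+1,\qquad h=(j+c)^2,\qquad h'=j^2,\qquad n=2h+2h'+c,$$
where $j\ge2$ is so large that $h+2<\lambda n$. Let $d$ be a large prime. Below, $o(1)$ refers to $d\to\infty$ with these parameters fixed, uniformly in the cocycle.

### A code

Let $\mathcal C_h\subset\mathbb F_d^{2h}$ consist of the $d^h(d-1)^2$ vectors
$$(v,v+\sigma),\qquad v\in\mathbb F_d^h,\quad\sigma=(y,yx,\dots,yx^{h-1}),\quad x,y\in\mathbb F_d^\times.$$
Any $h+2$ consecutive coordinates determine two consecutive coordinates of $\sigma$. They therefore determine $\sigma$, and then the whole codeword.

The nontrivial Fourier coefficients of the law of $\sigma$ have the form $\mathbb E\,e^{2\pi iyP(x)/d}$, where $P$ is a nonzero polynomial of degree less than $h$. They have modulus at most $h/(d-1)$. So for Hilbert space valued functions $\Phi,\Psi$ on $\mathbb F_d^h$ with mean zero,
$$\big|\mathbb E\langle\Phi(v),\Psi(v+\sigma)\rangle\big|\le\frac h{d-1}\|\Phi\|_{L^2}\|\Psi\|_{L^2}.\tag{6}$$

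### The presentation

Write each codeword as a word in *symbols* (position, value). Take one copy of $\mathcal C_h$ and $d^{h-h'}$ copies of $\mathcal C_{h'}$, all on disjoint sets of symbols. Pair the long words $w$ bijectively with the short words $u$.

For each pair form the *template*
$$w\,z\,u\,z'.$$
Here $z$ consists of $4p$ new symbols and $z'$ is one new symbol. These *private* symbols occur in no other template. Each template has length $n$ and has no repeated symbol.

Let $q$ be a large power of $2$. Identify the symbols with distinct elements of $\mathbb F_q$, so that
$$(t_1-t_2)/(t_1-t_3)$$
determines the ordered triple of distinct symbols $(t_1,t_2,t_3)$. This only requires avoiding the zeros of finitely many nonzero polynomials, which is possible for large $q$.

Let $\mathcal A$ be the set of $\alpha\in\mathbb F_q^\times$ such that $\alpha(t-t')\ne1$ for all symbols $t,t'$. For large $q$ we have $q-|\mathcal A|\le|\mathcal A|/d$.

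Regard $S=\mathbb F_q$ as the set of letters of a free group of rank $q/2$, the inverse of the letter $s$ being $s+1$. The relators of $G$ are the images of all templates under all substitutions
$$\phi(t)=\alpha t+\beta,\qquad\alpha\in\mathcal A,\quad\beta\in\mathbb F_q.$$
No generator occurs twice in a relator. The inverse of a relator is the image of the reversed template under $\phi+1$.

### Small cancellation

Three consecutive letters of a cyclic relator or its inverse determine their three symbols, by the ratio above. They then determine the substitution.

So a classical piece of length at least $3$ comes from a common prefix of two distinct cyclic permutations of templates or reversed templates. It contains no private symbol. It therefore lies inside a codeword, and has length at most $h+1$. This gives $C'(\lambda)$. Pieces containing a letter of $z$ have length at most $2$, which gives $C(p)$.

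In the Bass–Serre tree, relators have translation length $2n$. The interior factor vertices of a piece spell a classical piece. So a piece has length at most $2h+4<2\lambda n$, and contains at most four of the $4p$ vertices corresponding to $z$. Both conditions therefore hold over the free product too.

As a finitely presented $C(7)$ group, $G$ is hyperbolic. By (S1), no nonzero power of a generator is trivial, so $G$ is infinite.

### Property (T)

Suppose that $b$ satisfies (5). Choose a template and a substitution $\phi$ independently and uniformly, and write the resulting relator again as $wzuz'$. Each of its letters is uniform in $S$.

For distinct symbols $t,t'$, the numbers
$$\mathbb E_\beta\langle b(\alpha t+\beta),b(\alpha t'+\beta)\rangle$$
have modulus at most $1$. By (5), they sum to zero over $\alpha\in\mathbb F_q$. So their mean over $\mathcal A$ has modulus at most $1/d$. Therefore, if $m(\phi)$ is the mean of $b(\phi(t))$ over a fixed set of $d$ symbols, then
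$$\mathbb E\|m(\phi)\|^2\le2/d.\tag{7}$$

Split $w=w_1w_2$ into halves and write $w_2=s_1\cdots s_h$. Given $\phi$, the letters $s_i$ are independent. The means $m_i=\mathbb E[b(s_i)\mid\phi]$ satisfy (7). Put
$$\Psi=\sum_{i=1}^h\pi(s_1\cdots s_{i-1})\big(b(s_i)-m_i\big).$$
Given $\phi$, the summands have mean zero and are orthogonal in $L^2$. Hence
$$\|\Psi\|_{L^2}^2=h+o(1),\qquad\|b(w_2)-\Psi\|_{L^2}\le h\sqrt{2/d}=o(1).$$

The same construction for $w_1^{-1}$ gives $\Phi$ with the same estimates. Given $\phi$, the vectors $\Phi$ and $\Psi$ are mean zero functions of $v$ and $v+\sigma$ respectively. So (6) gives $\mathbb E\langle\Phi,\Psi\rangle=o(1)$.

Since $\|b(w)\|=\|b(w_2)-b(w_1^{-1})\|$, we conclude that
$$\|b(w)\|_{L^2}=\sqrt{2h}+o(1).$$
In the same way, $\|b(u)\|_{L^2}=\sqrt{2h'}+o(1)$.

But $wzuz'=1$ in $G$, and $z,z'$ together have $c$ letters. The triangle inequality gives
$$\sqrt2\,(j+c)\le\sqrt2\,j+c+o(1).$$
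This is false for large $d$. Hence $G$ has property (T). ∎

## References

- [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [AGHP] N. Alon, O. Goldreich, J. Håstad, R. Peralta, *Simple constructions of almost k-wise independent random variables*, Random Structures Algorithms 3 (1992).
- [As] C. Ashcroft, *Random groups do not have Property (T) at densities below 1/4*, preprint (2022).
- [CN] I. Chatterji, G. Niblo, *From wall spaces to CAT(0) cube complexes*, Internat. J. Algebra Comput. 15 (2005).
- [EKMNS] E. Einstein, S. Krishna M S, M. Montee, T. Ng, M. Steenbock, *Random quotients of free products*, arXiv:2502.08630.
- [EN] E. Einstein, T. Ng, *Relative cubulation of small cancellation free products*, arXiv:2111.03008.
- [Gr] M. Gromov, *Random walk in random groups*, with an addendum by L. Silberman, Geom. Funct. Anal. 13 (2003).
- [Ha] M. Hagen, *Cocompactly cubulated crystallographic groups*, J. London Math. Soc. 90 (2014).
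- [JW] K. Jankiewicz, D. Wise, *Cubulating small cancellation free products*, arXiv:2111.03948.
- [Kl] B. Kleiner, *A new proof of Gromov's theorem on groups of polynomial growth*, J. Amer. Math. Soc. 23 (2010).
- [LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977.
- [MP] J. Mackay, P. Przytycki, *Balanced walls for random groups*, Michigan Math. J. 64 (2015).
- [MS] A. Martin, M. Steenbock, *A combination theorem for cubulation in small cancellation theory over free products*, arXiv:1409.3678.
- [MuP] Z. Munro, H. Petyt, *Coarse obstructions to cocompact cubulation*, arXiv:2407.09275.
- [MW] J. McCammond, D. Wise, *Fans and ladders in small cancellation theory*, Proc. London Math. Soc. 84 (2002).
- [NR] G. Niblo, L. Reeves, *Groups acting on CAT(0) cube complexes*, Geom. Topol. 1 (1997).
- [Op] I. Oppenheim, *The property (T) threshold for random groups and Banach fixed point properties*, arXiv:2609.21255.
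- [OP] D. Osajda, T. Prytuła, *Classifying spaces for families of subgroups for systolic groups*, Groups Geom. Dyn. 12 (2018).
- [RV] E. Rozenman, S. Vadhan, *Derandomized squaring of graphs*, RANDOM 2005.
- [Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).
- [Wi] D. Wise, *Cubulating small cancellation groups*, Geom. Funct. Anal. 14 (2004).
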